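# The optimal arithmetic condition for KAM theory in configuration space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Corsi, Gentile and Procesi proved that, near an elliptic equilibrium with Diophantine frequency vector, the Lindstedt series of Moser's modifying terms problem converges in Cartesian coordinates. We determine, in every dimension $d$, exactly which frequency vectors have this property. The criterion is the existence of a decreasing sequence of norms on $\mathbb R^d$ whose decrements compensate the small divisors. If it holds, the series converges for every analytic force, Hamiltonian or not. If it fails, the series diverges for a generic potential. The criterion is equivalent to the Bryuno condition for $d=2$ and strictly weaker for $d\ge3$, and we measure the gap with sharp exponents.

## 1. Introduction

Consider $d$ harmonic oscillators with rationally independent frequencies $\omega_1,\dots,\omega_d$, coupled by an analytic force which is at least quadratic in the positions. In general the coupling changes the frequencies. Following Moser [M], one can try to restore them by adding a counterterm $\eta_jx_j$ to the $j$-th equation. Both the quasi-periodic solution and the counterterm can be computed as formal power series (Lindstedt series), and the question is whether these converge.

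Corsi, Gentile and Procesi [CGP] proved convergence for Diophantine $\omega$, by exhibiting cancellations in a tree expansion. They also remarked that the Bryuno condition [B] could be treated. Related counterterm theorems near elliptic equilibria are in [EFK, BMP], and the Bryuno condition is the usual hypothesis in neighbouring problems [R, EV].

With two frequencies the Bryuno condition is known to be optimal in several small divisor problems [Y, D, Bo]. With more frequencies the situation is different. Krikorian, Wang, You and Zhou [KWYZ] went beyond it for forced circle flows. The work closest to ours is that of Argentieri and Corsi [AC]. They linearise analytic diffeomorphisms of the torus under a *weak Bryuno condition*, in which the loss of analyticity depends on the direction, and they construct non-Bryuno vectors satisfying it. Their result is a sufficiency theorem. For linearisation on the torus, finding the optimal condition with three or more frequencies is described as open in [AC] and in [CLGMM].

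In this paper we give a condition which is necessary and sufficient for the problem of [CGP], for any number of frequencies. It has a simple geometric meaning. The imaginary parts of the angles range in a convex body, and a small divisor $\omega\cdot\nu$ cuts from this body a cap of depth about $|\nu|^{-1}\log(1/|\omega\cdot\nu|)$ in the direction $\nu$. The Bryuno condition asks that the sum of the depths be finite. What matters is only that a large enough body survive all the cuts.

The idea of a direction-dependent loss, and of examples with well separated resonant directions, comes from [AC]. We do not claim a formal implication between their condition and ours, and we do not treat diffeomorphisms of the torus. Our convergence proof is a Newton scheme in a moving frame, in the spirit of [LGJV].

The main new point is necessity. The propagators $((\omega\cdot\nu)^2-\omega_j^2)^{-1}$ change sign, so lower bounds are not directly available. We show that the series of a forced Morse oscillator contains, as its terms of top degree, a series with nonnegative coefficients. This is similar to the series of the semistandard map, whose positivity was exploited by Davie [D]. From its convergence we then reconstruct the convex bodies. To pass from generic convergence to uniform bounds we use a polynomial argument of the kind found in [PM].

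## 2. Statement of the results

Let $d\ge2$ and consider the equations
$$\ddot x_j+\omega_j^2x_j+\varepsilon^{-1}f_j(\varepsilon x)+\eta_jx_j=0,\qquad j=1,\dots,d, \tag{2.1}$$
where $f(x)=O(|x|^2)$ is real analytic near the origin. These are the equations of [CGP, Theorem 1]. We always assume that $\omega$ is non-resonant, that is, $\omega\cdot\nu\ne0$ for all $\nu\in\mathbb Z^d_*=\mathbb Z^d\setminus\{0\}$. We denote by $|\cdot|$ the $\ell^1$ norm, by $|\cdot|_2$ the Euclidean norm and by $e_j$ the unit vectors, and we set
$$L(\nu)=\log\frac1{|\omega\cdot\nu|}.$$

We look for solutions $x(t)=\sum_\nu x_\nu e^{i\omega\cdot\nu t}$ with $x_{j,e_j}=c_j$ and $x_{j,-e_j}=c_j^*$, which reduce to the harmonic ones at $\varepsilon=0$. There is exactly one formal solution (Section 3.1). It has the form
$$x(t)=\varepsilon^{-1}u(\varepsilon z,\varepsilon w),\qquad \eta=\eta(\varepsilon^2z_1w_1,\dots,\varepsilon^2z_dw_d),\qquad z_j=c_je^{i\omega_jt},\quad w_j=c_j^*e^{-i\omega_jt},$$
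where $u$ and $\eta$ are formal power series. We say that the Lindstedt series *converges* if $u$ and $\eta$ converge near the origin.

**Definition.** The vector $\omega$ satisfies *condition* (C) if there are norms $N_0\ge N_1\ge N_2\ge\cdots$ on $\mathbb R^d$ such that, for all $n\ge0$ and $\nu\in\mathbb Z^d_*$,
$$L(\nu)\ge2^n\quad\Longrightarrow\quad N_n(\nu)-N_{n+1}(\nu)\ge2^n. \tag{2.2}$$

It is enough to check (2.2) for large $n$, since for the remaining values one can set $N_n=N_{n+1}+2^n|\cdot|$.

Let $\mathcal V$ be the Banach space of real potentials $V(x)=\sum_{|m|\ge3}V_mx^m$ with $\|V\|=\sum|V_m|<\infty$.

**Theorem 1.**

(i) *If $\omega$ satisfies* (C)*, the Lindstedt series converges for every $f$. Thus there are $\rho>0$ and a unique counterterm $\eta(\varepsilon,c)$, holomorphic for $|\varepsilon|\max_j|c_j|<\rho$, such that (2.1) has a quasi-periodic solution normalised as above and holomorphic for*
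$$|\varepsilon|\max_j|c_j|e^{|\omega_j|\,|\mathrm{Im}\,t|}<\rho.$$
*Both are real for real $\varepsilon$ and $t$.*

(ii) *If $\omega$ does not satisfy* (C)*, the series $u$ diverges for $f=\nabla V$, for all $V$ in a residual subset of $\mathcal V$.*

Holomorphy in $c$ means holomorphy in $c$ and $c^*$ as independent variables. The domain in [CGP] is $|\varepsilon|\max\{|c_1|,\dots,|c_d|,1\}^3\le\eta_0$. Ours has the natural form, since the series depend only on $\varepsilon c$.

The same criterion holds for Hamiltonian perturbations which depend on the momenta, the setting of [CGP, Theorem 2]. For $F(x,y)$ real analytic and at least cubic, set $F_\varepsilon=\varepsilon^{-2}F(\varepsilon x,\varepsilon y)$ and consider
$$\dot x_j=y_j+\partial_{y_j}F_\varepsilon,\qquad \dot y_j=-(\omega_j^2+\eta_j)x_j-\partial_{x_j}F_\varepsilon. \tag{2.3}$$
We normalise $x_{j,\pm e_j}$ as before; the first equation then fixes $y_{j,\pm e_j}$.

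**Theorem 2.** *The conclusion of Theorem 1(i) holds for (2.3), for every $F$, if and only if $\omega$ satisfies* (C).

To compare (C) with conditions on the size of the small divisors alone, set
$$Q_n=\min\{|\nu|:\nu\in\mathbb Z^d_*,\ L(\nu)\ge2^n\},\qquad b_n=2^n/Q_n.$$
Up to an additive constant, $\max_{0<|\nu|\le2^m}L(\nu)$ is comparable to $\sum_{n:\,Q_n\le2^m}2^n$. Multiplying by $2^{-m}$ and summing over $m$, one sees that the Bryuno condition is equivalent to $\sum b_n<\infty$.

**Theorem 3.** *One has*
$$\sum_nb_n<\infty\quad\Longrightarrow\quad\text{(C)}\quad\Longrightarrow\quad\sum_nb_n^{d/2}<\infty.$$
*In particular, for $d=2$ condition* (C) *is the Bryuno condition. For $d\ge3$ both exponents are sharp. There is a vector satisfying* (C) *with $\sum b_n^p=\infty$ for all $p<d/2$, and there is a non-resonant vector not satisfying* (C) *with $\sum b_n^p<\infty$ for all $p>1$.*

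Section 3 introduces the formal series and the norms. Theorem 1(i) is proved in Section 4, Theorem 1(ii) in Sections 5 and 6, and Theorem 3 in Section 7. The additional argument needed for Theorem 2 is in Appendix A. The letter $C$ denotes positive constants which may change from line to line.

## 3. Preliminary results

### 3.1 The formal series

We write (2.1) and (2.3), at $\varepsilon=1$, as first order systems with vector field
$$X(x,y,\eta)=\big(y,-(\omega^2+\eta)x\big)+P(x,y).$$
Here $P$ is at least quadratic, and products such as $\eta x$ are taken componentwise. For (2.1) one has $P=(0,-f(x))$. We allow complex coefficients in $P$.

The *momentum* of a monomial $z^aw^b$ is $\nu=a-b$. Let $D$ be the derivation which multiplies such a monomial by $i\omega\cdot\nu$.

**Lemma 3.1.** *There are unique formal series $K=(u,v)$ in $(z,w)$, and $\eta,\kappa$ in $(z_1w_1,\dots,z_dw_d)$, all without constant term, such that*
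$$DK=X(K,\eta)-(0,\kappa v)$$
*and the parts of $u_j$ with momenta $e_j$ and $-e_j$ are $z_j$ and $w_j$. The coefficients of degree $n$ are polynomials of degree at most $n$ in the Taylor coefficients of $P$. If $P=(0,-f(x))$, then $\kappa=0$.*

*Proof.* In degree one, $u_j=z_j+w_j$ and $v_j=i\omega_j(z_j-w_j)$. In degree $n\ge2$ the unknowns are the homogeneous parts $K^{(n)}$, $\eta^{(n-1)}$ and $\kappa^{(n-1)}$.

On monomials of momentum $\nu\ne\pm e_j$, the pair $(u_j^{(n)},v_j^{(n)})$ solves a linear system with determinant $\omega_j^2-(\omega\cdot\nu)^2\neq0$. For $\nu=\pm e_j$ the normalisation gives $u_j^{(n)}=0$, and the first equation gives $v_j^{(n)}$. The second equation then prescribes
$$(\eta_j^{(n-1)}+i\omega_j\kappa_j^{(n-1)})z_j\qquad\text{and}\qquad(\eta_j^{(n-1)}-i\omega_j\kappa_j^{(n-1)})w_j.$$
These can be solved, because every monomial of momentum $e_j$ (respectively $-e_j$) is $z_j$ (respectively $w_j$) times a monomial in the products $z_iw_i$. By induction, $K^{(n)}$, $\eta^{(n-1)}$ and $\kappa^{(n-1)}$ have degree at most $n-1$ in $P$.

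If $P=(0,-f(x))$, then $(u(w,z),-v(w,z),\eta,-\kappa)$ is also a solution, so $\kappa=0$. ∎

**Remark 3.2.** If $P$ is real, uniqueness shows that $K$, $\eta$ and $\kappa$ are real when $w=z^*$.

The same recursion also applies to power series in $\varepsilon$ whose coefficients are functions of $\theta\in\mathbb T^d$, with $D=\omega\cdot\partial_\theta$ and $P$ replaced by $P_\varepsilon=\varepsilon^{-1}P(\varepsilon\,\cdot)$. Impose $u_{j,\pm e_j}=c_j\ne0$ and require the counterterms to vanish at $\varepsilon=0$. Then the only solution is obtained from Lemma 3.1 by scaling and substituting $z_j=c_je^{i\theta_j}$, $w_j=c_je^{-i\theta_j}$.

### 3.2 Weighted norms

Set $\delta_k=\exp(-2^{(k+1)/2})$, so that $\delta_{k+1}=\delta_k^{\sqrt2}$.

**Lemma 3.3.** *Assume* (C)*. There is $s\ge1$ such that $|\omega\cdot\nu|\ge e^{-s|\nu|}$ on $\mathbb Z^d_*$. Moreover there is a non-increasing family of norms $\mathcal N_\tau\ge3s|\cdot|$, $\tau\ge0$, such that, for every integer $k\ge0$ and $\tau\in\{k,k+\frac12\}$,*
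$$\mathcal N_\tau-\mathcal N_{\tau+1/2}\ge2^{-k-3}|\cdot|,\qquad \mathcal N_\tau(\nu)-\mathcal N_{\tau+1/2}(\nu)\ge20\log\frac1{\delta_k}\quad\text{if }\nu\in\mathbb Z_*^d,\ |\omega\cdot\nu|\le\delta_k.$$

*Proof.* If $2^n\le L(\nu)<2^{n+1}$, then (2.2) gives $L(\nu)\le2N_0(\nu)$. This proves the first claim.

Extend $N_n$ to real indices by linear interpolation and set
$$\mathcal N_\tau=160N_{\tau/2}+(3s+2^{-\tau})|\cdot|.$$
The first inequality is clear. For the second, let $n=\lfloor k/2\rfloor$. Then $2^n\le\log(1/\delta_k)\le2^{n+1}$ and $[\tau/2,\tau/2+1/4]\subset[n,n+1]$. If $|\omega\cdot\nu|\le\delta_k$, the decrement at $\nu$ is therefore at least $160\cdot2^n/4$. ∎

For $a=\sum a_\nu e^{i\nu\cdot\theta}$ define
$$\|a\|_\tau=\sum|a_\nu|e^{\mathcal N_\tau(\nu)},\qquad\|a\|_{(r)}=\sum|a_\nu|e^{r|\nu|},\qquad\langle a\rangle=a_0.$$
For vectors and matrices we sum over the entries. By the triangle inequality these norms are submultiplicative.

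Let $\Pi_k$ be the projection on the modes with $0<|\omega\cdot\nu|\le\delta_k$. Let $\mathcal I_k$ divide the modes with $|\omega\cdot\nu|>\delta_k$ by $i\omega\cdot\nu$ and annihilate the others. Then $D\mathcal I_ka=a-\Pi_ka-\langle a\rangle$. Writing $\partial=\partial_\theta$, for $\tau\in\{k,k+\frac12\}$ we have
$$\|\mathcal I_ka\|_\tau\le\delta_k^{-1}\|a\|_\tau,\qquad\|\Pi_ka\|_{\tau+1/2}\le\delta_k^{20}\|a\|_\tau,\qquad\|\partial a\|_{\tau+1/2}\le C\delta_k^{-1}\|a\|_\tau. \tag{3.1}$$
We also have a bound which is uniform in $k$:
$$\|\mathcal I_ka\|_{(r)}\le\|a\|_{(r+s)}. \tag{3.2}$$

## 4. Convergence of the Lindstedt series

Assume (C). Fix $c\in\mathbb C^d$ with $|c_j|=1$ for all $j$, and let $\varepsilon$ be complex and small. In this section $X$ contains $P_\varepsilon$ in place of $P$. We solve $DK=X(K,\eta)$ on $\mathbb T^d$ with $u_{j,\pm e_j}=c_j$. All constants are independent of $k$, $c$ and $\varepsilon$.

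### 4.1 The moving frame

A *state* consists of $K=(u,v)$, a vector $\eta\in\mathbb C^d$, a $2d\times d$ matrix function $W$ and a $d\times d$ matrix function $T$. Let $A=\partial_{(x,y)}X(K,\eta)$ and $M=(\partial K,W)$. The *errors* of the state are
$$E=DK-X(K,\eta),\qquad E'=DW-AW+\partial K\,T.$$
Since $\partial E=(D-A)\partial K$, for $\xi=(\xi^\parallel,\xi^\perp)$ one has
$$(D-A)(M\xi)=M\big(D\xi^\parallel-T\xi^\perp,\ D\xi^\perp\big)+(\partial E,E')\,\xi. \tag{4.1}$$

The unperturbed state has $\eta=0$, $T=0$ and
$$(u_j^0,v_j^0)=2c_j(\cos\theta_j,-\omega_j\sin\theta_j).$$
The $j$-th column of $W^0$ is this vector placed in the plane $(x_j,y_j)$. The errors of this state are $O(\varepsilon)$ in the norm $\|\cdot\|_0$. The matrix $M^0$ splits into $2\times2$ blocks with constant determinants $4\omega_jc_j^2$.

We call a state *admissible at $\tau$* if $u_{j,\pm e_j}=c_j$ and
$$\|K-K^0\|_\tau+\|\partial K-\partial K^0\|_\tau+\|W-W^0\|_\tau+\|T\|_\tau+|\eta|\le r. \tag{4.2}$$
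Here $r$ is a small constant. For $r$ and $\varepsilon$ small, $M^{-1}$ and the first two derivatives of $X$ are bounded in $\|\cdot\|_\tau$ on admissible states, uniformly in $\tau$.

### 4.2 The iterative step

Take a state which is admissible at $k$ and satisfies $\|E\|_k+\|E'\|_k\le\delta_k^{20}$. We drop the index $k$ from $\delta_k$, $\Pi_k$ and $\mathcal I_k$.

*Correction of the torus.* For $h,a^\parallel,a^\perp\in\mathbb C^d$ set
$$g=(g^\parallel,g^\perp)=M^{-1}\big(E+(0,hu)\big),\qquad\xi^\perp=a^\perp-\mathcal Ig^\perp,\qquad\xi^\parallel=a^\parallel+\mathcal I(T\xi^\perp-g^\parallel).$$
We fix these $3d$ constants by the $3d$ linear equations
$$\langle g^\parallel-T\xi^\perp\rangle=0,\qquad(M\xi)_{x_j,\pm e_j}=0. \tag{4.3}$$

At the unperturbed state this system is triangular. Indeed, $h_j$ enters the first group of equations as $-h_j/(2\omega_j)$, while $a^\parallel$ and $a^\perp$ enter only the second group, as $c_j(a_j^\perp\pm ia_j^\parallel)$. The system involves only finitely many Fourier coefficients of expressions in which $\mathcal I$ is applied at most twice in succession. By (3.2) and $\mathcal N_k\ge3s|\cdot|$, its matrix is bounded and lies within $Cr$ of the unperturbed one, and its inhomogeneous term is bounded by $C\|E\|_k$.

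So for small $r$ the system has a unique solution, and
$$|h|+|a^\parallel|+|a^\perp|+\|g\|_k\le C\|E\|_k,\qquad\|\xi^\perp\|_k\le C\delta^{19},\qquad\|\xi\|_k\le C\delta^{18}.$$

Set $K_+=K+M\xi$ and $\eta_+=\eta+h$. The normalisation of $u$ is preserved, and $\|\partial(M\xi)\|_{k+1/2}\le C\delta^{17}$. By (4.1) and Taylor's formula the new error is
$$E_+=M\big(\Pi(g^\parallel-T\xi^\perp),\ \Pi g^\perp+\langle g^\perp\rangle\big)+(\partial E,E')\xi+R_2,\qquad\|R_2\|_k\le C\delta^{36}.$$
Therefore (3.1) gives
$$\|E_+\|_{k+1/2}\le C\delta^{36}+C|\langle g^\perp\rangle|. \tag{4.4}$$

*Correction of the frame.* Let $\tilde E'$ be the second error of the intermediate state $(K_+,\eta_+,W,T)$. Then $\|\tilde E'\|_{k+1/2}\le C\delta^{17}$. Write $\tilde E'=\partial K_+\,G^\parallel+WG^\perp$ and set
$$\Xi=-\mathcal IG^\perp,\qquad W_+=W+W\Xi,\qquad T_+=T+T\Xi-G^\parallel.$$
Using $(D-A_+)W=\tilde E'-\partial K_+T$, we find that the new second error is
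$$E_+'=W\big(\Pi G^\perp+\langle G^\perp\rangle\big)+\tilde E'\,\Xi.$$
Since $\|\Xi\|_{k+1/2}\le C\delta^{16}$, we obtain
$$\|E_+'\|_{k+1}\le C\delta^{33}+C|\langle G^\perp\rangle|. \tag{4.5}$$

It remains to control the two averages. We shall use the bounds
$$|\langle g^\perp\rangle|\le C(\|E\|_k+\|E'\|_k)^2,\qquad|\langle G^\perp\rangle|\le C\big(\|E_+\|_{k+1/2}+\|\tilde E'\|_{k+1/2}^2\big). \tag{4.6}$$
For (2.3) they are proved in Appendix A. For (2.1) both averages vanish, as we now show.

### 4.3 Symmetries

Let $\mathsf R(x,y)=(x,-y)$. Call a state *symmetric* if
$$K(-\theta)=\mathsf RK(\theta),\qquad W(-\theta)=\mathsf RW(\theta),\qquad T(-\theta)=T(\theta).$$
The unperturbed state is symmetric.

**Lemma 4.1.** *If $P=(0,-f(x))$ and the state is symmetric, then $\langle g^\perp\rangle=0$, $\langle G^\perp\rangle=0$, and the new state is symmetric.*

*Proof.* Each of $\partial K$, $E$, $E'$ and $(0,hu)$ satisfies $Y(-\theta)=-\mathsf RY(\theta)$. For any such $Y$, the first block of $M^{-1}Y$ is even and the second is odd. In particular $\langle g^\perp\rangle=0$.

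The operator $\mathcal I$ reverses parity, so $\xi^\perp$ is even and $\xi^\parallel-a^\parallel$ is odd. Hence the $x$-component of $M\xi-\partial K\,a^\parallel$ is even. The coefficients of $\partial u_j\,a^\parallel$ at $\pm e_j$ are $\pm ic_ja_j^\parallel$, so (4.3) forces $a^\parallel=0$. Thus the intermediate state is symmetric.

It follows that $G^\parallel$ is even and $G^\perp$ is odd. So $\langle G^\perp\rangle=0$, $\Xi$ is even, and the new state is symmetric. ∎

### 4.4 Proof of Theorem 1(i)

By (4.4)–(4.6), one step produces errors bounded by $C\delta_k^{33}$ in $\|\cdot\|_{k+1}$. It increases the left side of (4.2) by at most $C\delta_k^{16}$.

Since $20\sqrt2<33$, we can choose $k_0$ so that $C\delta_k^{33}\le\delta_{k+1}^{20}$ for $k\ge k_0$ and $C\sum_{k\ge k_0}\delta_k^{16}\le r$. Choose $\varepsilon_0>0$ so that the errors of the unperturbed state are at most $\delta_{k_0}^{20}$ for $|\varepsilon|\le\varepsilon_0$. Starting from that state at $k=k_0$, all the states of the iteration, including the intermediate ones, are admissible.

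The iterates are holomorphic in $\varepsilon$ and converge uniformly in $\|\cdot\|_{(3s)}$. The limit solves $DK=X(K,\eta)$, is bounded uniformly in $c$, and is the unperturbed solution at $\varepsilon=0$.

By Remark 3.2, its Taylor coefficients in $\varepsilon$ are the homogeneous polynomials of Lemma 3.1 evaluated at $z_j=c_je^{i\theta_j}$, $w_j=c_je^{-i\theta_j}$, and $\kappa$ vanishes at these points. As $c$ and $\theta$ vary, these points cover the torus $|z_j|=|w_j|=1$. By Cauchy's estimate and the maximum principle, $\kappa=0$ and
$$|K^{(n+1)}(z,w)|+|\eta^{(n)}(z,w)|\le C\varepsilon_0^{-n}\qquad\text{for }|z_j|,|w_j|\le1.$$
So the series converge on the polydisc of radius $\rho=\varepsilon_0$. Uniqueness and reality follow from Lemma 3.1 and Remark 3.2. ∎

## 5. A series with nonnegative coefficients

In this section and the next we assume that $u$ converges for all $V$ in a non-meagre subset of $\mathcal V$. We shall deduce (C), and this will prove Theorem 1(ii).

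### 5.1 Uniform bounds

**Lemma 5.1.** *Consider a family of complex potentials, at least cubic, which are holomorphic and uniformly bounded on a fixed polydisc. Then the coefficients of degree $n$ of $u$ are bounded by $C^n$, uniformly in the family.*

*Proof.* For $l\in\mathbb N$, the set of $V\in\mathcal V$ such that all coefficients of degree $n$ are bounded by $l^n$, for all $n$, is closed. The union of these sets is non-meagre, so one of them contains a ball, with centre $V_0$ say.

Let $V$ be complex with $\|V\|\le1$, and write $V-V_0=V'+iV''$ with $V',V''\in\mathcal V$. A coefficient of degree $n$, evaluated at $V_0+s'V'+s''V''$, is a polynomial of degree at most $n$ in $(s',s'')$. It is bounded by $l^n$ on a real square around the origin which does not depend on $V$. Bernstein's inequality says that a polynomial of degree $n$ bounded by $1$ on $[-1,1]$ is bounded by $(2|s|+1)^n$ at $s\in\mathbb C$. Applying it in each variable gives the bound $C^n$ at $(s',s'')=(1,i)$.

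Finally, the scaling $V\mapsto\lambda^{-2}V(\lambda x)$, with $\lambda$ small, brings the whole family into the unit ball. It multiplies the coefficients of degree $n$ by $\lambda^{n-1}$. ∎

Let $\lambda$ be a complex parameter with $|\lambda|\le1/4$, and set
$$\chi=x_2^2\prod_{j=2}^d\frac1{1-x_j},\qquad\Phi(U)=\frac{U}{1-U}\,\chi.$$
We consider the force
$$f_1=\omega_1^2\big(e^{2x_1}-e^{x_1}-x_1-\Phi(\lambda e^{-x_1})\big),\qquad f_2=\dots=f_d=0. \tag{5.1}$$
It is not a gradient, but it is a limit of rescaled gradients.

**Lemma 5.2.** *For the force (5.1), the coefficients of degree $n$ of $u$ are bounded by $C^n$, uniformly in $\lambda$.*

*Proof.* Let $Y=\int_0^{x_1}f_1\,dx_1$. Apply Lemma 5.1 to the potentials $\sigma^2Y(x_1/\sigma,x_2,\dots,x_d)$ with $|\sigma|=1$. After rescaling $x_1$, $z_1$ and $w_1$ by $\sigma$, the force becomes $(f_1,\sigma^2\partial_2Y,\dots,\sigma^2\partial_dY)$. Its Lindstedt coefficients are polynomials in $\sigma$, bounded by $C^n$ for $|\sigma|=1$. By the maximum principle the same bound holds at $\sigma=0$. ∎

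### 5.2 The terms of top degree

Let $Z=D/(i\omega_1)$. It multiplies a monomial of momentum $\nu$ by the real number $\omega\cdot\nu/\omega_1$. We use a new variable $\zeta$ of momentum $e_1$.

**Lemma 5.3.** *There is a convergent power series $\phi$ in $(\zeta,z_2,z_3,w_3,\dots,z_d,w_d)$, divisible by $z_2$ and with nonnegative coefficients, such that*
$$Z^2\phi=\chi\sum_{m\ge1}\zeta^me^{m\phi}, \tag{5.2}$$
*where $\chi$ is evaluated at $x_2=z_2$ and $x_j=z_j+w_j$ for $j\ge3$.*

*Proof.* For the force (5.1) one has $u_j=z_j+w_j$ for $j\ge2$. Set $w_1=w_2=0$. Then $\eta_1$ does not depend on $z_2$, so it can be computed at $z_2=0$, where $\chi=0$. There the recursion of Lemma 3.1 has the solution $u_1=-\log(1-z_1)$, $\eta_1=0$. Thus $\eta_1=0$ for all $z_2$, and
$$Z^2u_1=e^{2u_1}-e^{u_1}-\Phi(U),\qquad U:=\lambda e^{-u_1}.$$

Set $\mathcal E=(Zu_1)^2-e^{2u_1}+2e^{u_1}$. Using $ZU=-U\,Zu_1$ one finds
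$$Z\mathcal E=\frac{2\chi\,ZU}{1-U},\qquad Z^2U=(\mathcal E+\Phi(U))\,U-\lambda,\qquad(ZU)^2=\mathcal EU^2-2\lambda U+\lambda^2. \tag{5.3}$$
At $z_2=0$ one has $\mathcal E=1$ and $U=\lambda+\zeta$, where $\zeta=-\lambda z_1$.

By non-resonance, $Z$ and $Z^2-1$ are invertible on monomials of positive degree in $z_2$. Hence the first two equations in (5.3) determine $\mathcal E$ and $U$ recursively in powers of $z_2$. In this recursion $z_1$ occurs only through $\zeta$. So $\mathcal E$ and $U$ are power series in $(\lambda,\zeta,z_2,z_3,w_3,\dots)$, and $U=0$ when $\lambda=\zeta=0$.

Let $\bar U$ be obtained from $U$ by setting $\lambda=0$ at fixed $\zeta$. Then $\bar U=\zeta e^\phi$ with $\phi$ divisible by $z_2$. The last two equations in (5.3) give
$$Z^2\phi=\frac{Z^2\bar U}{\bar U}-\Big(\frac{Z\bar U}{\bar U}\Big)^2=\Phi(\bar U),$$
which is (5.2). Since $Z^2$ acts by positive factors on the monomials involved, induction on the degree in $z_2$ shows that the coefficients of $\phi$ are nonnegative.

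The coefficient of $\zeta^a$ in $\bar U$ is, up to sign, the coefficient of $\lambda^az_1^a$ in $\lambda e^{-u_1}$. By Lemma 5.2, the latter function is holomorphic in a polydisc in all its variables, including $\lambda$. So $\bar U$ converges, and hence so does $\phi$. ∎

Substitute $\zeta=\rho e^{i\theta_1}$, $z_j=\rho e^{i\theta_j}$ and $w_j=\rho e^{-i\theta_j}$ in $\phi$. Take $\rho<1$ so small that all the series in (5.2) converge and the Fourier coefficients $\phi_\nu$ lie in $[0,1]$.

Coefficientwise, $e^{m\phi}\ge(1+\phi)^m\ge\phi^p$ for $0\le p\le m$. Moreover, the Fourier coefficient of $\chi$ at $\mu'=(\mu_2,\dots,\mu_d)$ is at least $\rho^{|\mu'|}$ if $\mu_2\ge2$. Hence (5.2) gives
$$\phi_\nu\ge\frac{\omega_1^2}{(\omega\cdot\nu)^2}\,\rho^{|\mu|}\prod_{i=1}^p\phi_{\nu^i}\qquad\text{if}\quad\nu=\mu+\sum_{i=1}^p\nu^i\ne0,\quad\mu_1\ge\max\{p,1\},\quad\mu_2\ge2. \tag{5.4}$$

## 6. Reconstruction of the norms

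Set $R=\log(1/\rho)$, $\alpha=e_1+2e_2$ and $\gamma=\min_j|\omega_j|/(2d^2\max_j|\omega_j|)$. Define the convex cones
$$\mathcal C=\{\xi\in\mathbb R^d:\xi_1,\xi_2\ge0\},\qquad\Gamma=\{\xi\in\mathbb R^d:\xi_1,\xi_2\ge\gamma|\xi|\}.$$

**Lemma 6.1.** *There are a constant $C_0>0$ and a subadditive function $\ell$ on $\mathcal C\cap\mathbb Z^d$, with $0\le\ell(\xi)\le R|\xi|$, such that*
$$\ell(\nu+\alpha)\le\ell(\nu)-2L(\nu)+C_0\qquad\text{if }\nu_1\ge1,\ \nu_2\ge2. \tag{6.1}$$

*Proof.* Let $\ell(\xi)$ be the infimum of
$$R|\mu|+\sum_{i=1}^p(3R-\log\phi_{\nu^i})$$
over all decompositions $\xi=\mu+\sum_{i=1}^p(\nu^i+\alpha)$ with $p\ge0$, $\mu\in\mathcal C\cap\mathbb Z^d$ and $\phi_{\nu^i}>0$. Subadditivity and the two bounds are immediate.

Given such a decomposition of $\nu$, apply (5.4) with $\mu+p\alpha$ in place of $\mu$. Taking the infimum gives
$$-\log\phi_\nu\le\ell(\nu)-2L(\nu)-2\log|\omega_1|.$$
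On the other hand, $\ell(\nu+\alpha)\le3R-\log\phi_\nu$. ∎

We call a function *sublinear* if it is subadditive and positively homogeneous.

**Lemma 6.2.** *Let $h$ be sublinear on $\mathcal C$ with $0\le h\le R|\cdot|$, and set $R'=2R/\gamma$. Then $h(\xi)\le h(\mu)+R'|\xi-\mu|$ for all $\xi\in\Gamma$ and $\mu\in\mathcal C$.*

*Proof.* We may assume $\xi\ne0$ and $\xi\ne\mu$. Let $t=\gamma|\xi|/|\xi-\mu|$. Then $\xi'=\xi+t(\xi-\mu)$ lies in $\mathcal C$ and $|\xi'|\le2|\xi|$. Since $(1+t)\xi=t\mu+\xi'$, we get $t\,h(\xi)\le t\,h(\mu)+2R|\xi|$. ∎

**Lemma 6.3.** *There are $B>0$ and nonnegative sublinear functions $\tilde h_0\ge\tilde h_1\ge\cdots$ on $\mathbb R^d$ such that, for large $n$,*
$$\tilde h_n(\nu)-\tilde h_{n+1}(\nu)\ge2^{n-1}\qquad\text{for all }\nu\in\mathcal R_n:=\{\nu\in\Gamma\cap\mathbb Z^d_*:L(\nu)\ge B2^n\}.$$

*Proof.* Take $B$ so large that $2B\ge d+2+C_0+3R'$ and that every $\nu\in\mathcal R_0$ has $\nu_1\ge1$ and $\nu_2\ge2$. On $\mathcal C$ define $h_0=R|\cdot|$ and
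$$h_{n+1}(\xi)=\inf\Big\{h_n(\mu)+\sum_it_i\big(h_n(\nu^i+\alpha)-2^n\big)\Big\}. \tag{6.2}$$
The infimum is over all finite decompositions $\xi=\mu+\sum_it_i(\nu^i+\alpha)$ with $\mu\in\mathcal C$, $t_i\ge0$ and $\nu^i\in\mathcal R_n$.

We prove by induction that $h_n$ is sublinear, that $0\le h_n\le R|\cdot|$, and that
$$\ell\le h_n+(d+1)2^n\qquad\text{on }\mathcal C\cap\mathbb Z^d. \tag{6.3}$$
This is clear for $n=0$. Assume it for some $n$.

1. For $\nu\in\mathcal R_n$, combining (6.1), (6.3) and Lemma 6.2 gives
$$\ell(\nu+\alpha)\le h_n(\nu+\alpha)+3R'+(d+1)2^n+C_0-2B2^n\le h_n(\nu+\alpha)-2^n.$$

2. Take a decomposition of an integer vector $\xi$, and let $\Lambda$ be the corresponding value in (6.2). Apply Carathéodory's theorem for cones to the vectors $(\nu^i+\alpha,\ h_n(\nu^i+\alpha)-2^n)\in\mathbb R^{d+1}$. We may then assume that there are at most $d+1$ indices $i$, without changing $\Lambda$.

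3. Let $p_i=\lfloor t_i\rfloor$. The vector
$$\mu^*=\xi-\sum p_i(\nu^i+\alpha)=\mu+\sum(t_i-p_i)(\nu^i+\alpha)$$
lies in $\mathcal C\cap\mathbb Z^d$. By subadditivity of $\ell$, item 1, (6.3) and sublinearity of $h_n$,
$$\begin{aligned}\ell(\xi)&\le h_n(\mu^*)+(d+1)2^n+\sum p_i\big(h_n(\nu^i+\alpha)-2^n\big)\\&\le\Lambda+(d+1)2^n+2^n\sum(t_i-p_i)\le\Lambda+(d+1)2^{n+1}.\end{aligned}$$
This is (6.3) for $n+1$.

4. If $\xi\in\mathcal C$ is rational, apply item 3 to its integer multiples $m\xi$. Since $\ell\ge0$, letting $m\to\infty$ gives $h_{n+1}(\xi)\ge0$. A general $\xi\in\mathcal C$ is a limit of rational vectors $\xi'\in\xi+\mathcal C$, and $h_{n+1}(\xi')\le h_{n+1}(\xi)+R|\xi'-\xi|$. So $h_{n+1}\ge0$ on $\mathcal C$. Sublinearity and the bound $h_{n+1}\le h_n$ follow from (6.2). This completes the induction.

For $\nu\in\mathcal R_n$, Lemma 6.2 and (6.2) now give
$$h_{n+1}(\nu)\le h_{n+1}(\nu+\alpha)+3R'\le h_n(\nu+\alpha)-2^n+3R'\le h_n(\nu)-2^n+3R+3R'.$$
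Finally set $\tilde h_n(\xi)=\inf_{\mu\in\mathcal C}\big(h_n(\mu)+R'|\xi-\mu|\big)$ for $\xi\in\mathbb R^d$. These functions are nonnegative, sublinear and non-increasing in $n$. By Lemma 6.2 they coincide with $h_n$ on $\Gamma$. ∎

*Proof of Theorem 1(ii).* The conclusion of Lemma 5.1 is unchanged if we permute the coordinates. It is also unchanged if we replace $\omega_j$ by $-\omega_j$, which only exchanges $z_j$ and $w_j$. Hence Lemma 6.3 holds for each of the finitely many cones
$$\{\xi:\ \sigma\xi_i\ge\gamma|\xi|,\ \sigma'\xi_j\ge\gamma|\xi|\},\qquad i\ne j,\quad\sigma,\sigma'=\pm1,$$
and we may take a common value $B=2^m$.

These cones contain every $\nu\in\mathbb Z^d_*$ with $|\omega\cdot\nu|\le\frac12\min_j|\omega_j|$. Indeed, the largest coordinate satisfies $|\nu_i|\ge|\nu|/d$. Moreover $|\sum_{j\ne i}\omega_j\nu_j|\ge|\omega_i\nu_i|/2$, so $|\nu_j|\ge\gamma|\nu|$ for some $j\ne i$.

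For $n\ge m$ set
$$N_n(\xi)=|\xi|+2B\sum_{\text{cones}}\big(\tilde h_{n-m}(\xi)+\tilde h_{n-m}(-\xi)\big).$$
This is a non-increasing sequence of norms which satisfies (2.2) for large $n$. So (C) holds. Equivalently, if (C) fails, then $u$ converges only on a meagre subset of $\mathcal V$. ∎

## 7. Comparison with the Bryuno condition

### 7.1 The two implications

If $\sum b_n<\infty$, the norms $N_n=(1+\sum_{m\ge n}b_m)|\cdot|$ satisfy (2.2).

Conversely, assume (C). Let $\mathcal B_n$ be the convex body in $\omega^\perp$ whose support function is the restriction of $N_n+|\cdot|_2$. These bodies decrease, and each is the sum of a convex body and the unit ball.

Let $\nu$ realise $Q_n$, and let $\bar\nu$ be its orthogonal projection on $\omega^\perp$. Then $|\nu-\bar\nu|\le Ce^{-2^n}$, so $N_n(\bar\nu)-N_{n+1}(\bar\nu)\ge2^{n-1}$ for large $n$. Thus the supporting hyperplanes of $\mathcal B_n$ and $\mathcal B_{n+1}$ in the direction $\bar\nu$ are at distance at least $b_n/2$.

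The body $\mathcal B_n$ contains a unit ball tangent to its supporting hyperplane. So $\mathcal B_n\setminus\mathcal B_{n+1}$ contains a cap of that ball of height $\min\{b_n/2,1\}$. The $(d-1)$-dimensional volume of this cap is at least $C^{-1}\min\{b_n,1\}^{d/2}$. The caps are disjoint and lie in $\mathcal B_0$, so $\sum b_n^{d/2}<\infty$.

### 7.2 Vectors with prescribed resonances

Let $d\ge3$, and write $\xi=(\xi',\xi_d)$ with $\xi'\in\mathbb R^{d-1}$.

**Lemma 7.1.** *For $k\ge1$, let unit vectors $v_k\in\mathbb R^{d-1}$ and numbers $\beta_k\in(0,1]$ and $\epsilon_k>0$ be given. There are a non-resonant $\omega\in[1,2]^d$, primitive vectors $\nu_k\in\mathbb Z^d$ and integers $0\le n_1<n_2<\cdots$ such that:*

(a) *the direction $\tilde v_k=\nu_k'/|\nu_k'|_2$ is within $\epsilon_k$ of $v_k$, and $|\nu_{k+1}|\ge2^k|\nu_k|$;*

(b) *both $\beta_k|\nu_k'|_2$ and $L(\nu_k)$ lie in $[2^{n_k},2^{n_k+1})$;*

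(c) *$L(\nu)\le C+\sqrt{|\nu|}$ for every $\nu$ which is not a multiple of some $\nu_k$.*

*Proof.* Let $\psi(\nu)=\gamma_0e^{-\sqrt{|\nu|}}$. We construct vectors $\omega^{(k)}\in(1,2)^d$, Diophantine with exponent $d+1$, such that
$$\tfrac12<e^{2^{n_i}}\,\omega^{(k)}\cdot\nu_i<1\quad(i\le k),\qquad|\omega^{(k)}\cdot\nu|>\psi(\nu)\quad\Big(\nu\ne0,\ \nu\notin\bigcup_{i\le k}\mathbb Z\nu_i\Big). \tag{7.1}$$
For $k=0$, take any such Diophantine vector and $\gamma_0$ small.

Given $\omega^{(k-1)}$, choose a very long primitive vector $\nu_k'$ with direction close to $v_k$. Choose the last coordinate of $\nu_k$ so that $|\omega^{(k-1)}\cdot\nu_k|\le1$, and define $n_k$ by the first condition in (b). Put $q=|\nu_k|$. In the hyperplane $\omega\cdot\nu_k=\frac34e^{-2^{n_k}}$, let $\Delta$ be the disc of radius $1/q$ centred at the projection of $\omega^{(k-1)}$. All its points are within $C/q$ of $\omega^{(k-1)}$.

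For $|\nu|\le q^{1/(2d+4)}$ and $q$ large, the points of $\Delta$ inherit the Diophantine bound of $\omega^{(k-1)}$, with half the constant. That bound exceeds $\psi(\nu)$ outside a finite set of $\nu$ which does not depend on $q$. On this finite set, and for $\nu_1,\dots,\nu_{k-1}$, the strict inequalities (7.1) persist by continuity.

For $\nu\notin\mathbb Z\nu_k$, the function $\omega\mapsto\omega\cdot\nu$ has gradient at least $1/q$ along $\Delta$. So the set where $|\omega\cdot\nu|\le t$ has relative measure at most $Cq^2t$ in $\Delta$. The sum of $Cq^2\psi(\nu)$ over $|\nu|>q^{1/(2d+4)}$ tends to zero as $q\to\infty$. By the Borel–Cantelli lemma, the same estimate shows that almost every point of $\Delta$ is Diophantine with exponent $d+1$. So for large $q$ we can choose $\omega^{(k)}\in\Delta$ satisfying (7.1).

If the lengths $q$ grow fast enough, $\omega^{(k)}$ converges. The limit satisfies (7.1) for all $k$ with weak inequalities, the second one for the vectors $\nu$ in (c). This gives (a)–(c). ∎

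Put $n_0=-1$, and let $k(n)$ be the index with $n_{k-1}<n\le n_k$. By (b) and (c), there is $C_1$ such that
$$L(\nu)\ge2^n\quad\Longrightarrow\quad|\nu|\ge4^n/C_1\quad\text{or}\quad\nu\in\mathbb Z\nu_i\ \text{ for some }i\ge k(n). \tag{7.2}$$
Since $|\nu_k'|_2\le|\nu_k|\le C|\nu_k'|_2$, it follows that
$$b_{n_k}\ge\beta_k/C,\qquad b_n\le C_12^{-n}+2^{n-n_k}\beta_k\quad(k=k(n)).$$
Hence, for every $p>0$, the series $\sum b_n^p$ converges if and only if $\sum\beta_k^p$ does.

### 7.3 Sharpness of the exponents

*Aligned resonances.* Take $v_k=v$ fixed, $\epsilon_k=2^{-k}$ and $\beta_k=1/k$. Then $\sum b_n^p<\infty$ for all $p>1$. Moreover $\nu_k/|\nu_k'|_2=\hat v+O(2^{-k})$, where $\hat v\in\omega^\perp$ has $\hat v'=v$. If (C) held, we would have
$$N_{n_k}(\hat v)-N_{n_k+1}(\hat v)\ge\frac1{2k}-C2^{-k}.$$
This is impossible, because the left sides sum to at most $N_0(\hat v)$.

*Separated resonances.* For $l\ge3$ let $t_l=1/(l\log^2l)$. Choose a finite group of at least $C^{-1}t_l^{-(d-2)/2}$ unit vectors in $\mathbb R^{d-1}$, any two of which satisfy $|v\cdot v'|<1-t_l$. List the groups one after the other as $v_1,v_2,\dots$, and set $\beta_k=t_l$ in the $l$-th group. Take $\epsilon_k$ so small that the $\tilde v_k$ satisfy the same inequalities. For $p<d/2$,
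$$\sum_k\beta_k^p\ge C^{-1}\sum_lt_l^{\,p-(d-2)/2}=\infty.$$

It remains to check (C). Let $r_l=1+\sum_{m\ge l}t_m$, and let $Y_0\subset\mathbb R^{d-1}$ be the ball of radius $r_3$. For $k$ in the $l$-th group set
$$Y_k=\{y:\ |y|_2\le r_l,\ |\tilde v_i\cdot y|\le r_{l+1}\text{ for all }i\le k\text{ in the $l$-th group}\}.$$
These sets decrease, and by separation $r_l\tilde v_k\in Y_{k-1}$. So the seminorms $S_k(\xi)=\max_{y\in Y_k}\xi'\cdot y$ decrease, and
$$S_{k-1}(\nu_k)-S_k(\nu_k)\ge\beta_k|\nu_k'|_2\ge2^{n_k}.$$

For $k=k(n)$ define
$$N_n=\lambda_nS_{k-1}+(2-\lambda_n)S_k+\sigma_n|\cdot|,$$
$$\lambda_n=\sum_{m=n}^{n_k}2^{m-n_k}<2,\qquad\sigma_n=1+\sum_{m\ge n}\Big(C_12^{-m}+\frac{2^m}{|\nu_{k(m)+1}|}\Big).$$
The last series converges by (a) and (b). The $N_n$ are norms, and
$$N_n-N_{n+1}\ge2^{n-n_k}(S_{k-1}-S_k)+\Big(C_12^{-n}+\frac{2^n}{|\nu_{k+1}|}\Big)|\cdot|.$$
The three terms on the right give (2.2), respectively, for the multiples of $\nu_k$, for $|\nu|\ge4^n/C_1$, and for the multiples of $\nu_i$ with $i>k$. By (7.2) there are no other cases. This proves Theorem 3. ∎

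## Appendix A. Perturbations depending on the momenta

We prove Theorem 2. Necessity follows from Theorem 1(ii), by taking $F=V(x)$. For sufficiency we only have to verify (4.6), because Section 4 uses the form of $P$ nowhere else.

Here $X=J\nabla H_\eta$, where
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad H_\eta=\frac12\sum_j\big(y_j^2+(\omega_j^2+\eta_j)x_j^2\big)+F_\varepsilon.$$
In particular $A^{\rm t}J+JA=0$. For a state admissible at $\tau$, set $S=\partial K^{\rm t}J\,\partial K$ and $S'=\partial K^{\rm t}JW$. Differentiating gives
$$DS=\partial E^{\rm t}J\,\partial K+\partial K^{\rm t}J\,\partial E,\qquad DS'=\partial E^{\rm t}JW+\partial K^{\rm t}JE'-ST. \tag{A.1}$$

The matrix $\langle S\rangle$ is antisymmetric, and integration by parts shows that it is symmetric. So $\langle S\rangle=0$. Since $|\omega\cdot\nu|\ge e^{-s|\nu|}$ and $\mathcal N_\tau\ge3s|\cdot|$, equations (A.1) yield
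$$\|S\|_{(s)}\le C\|E\|_\tau,\qquad\|S'-\langle S'\rangle\|_{(0)}\le C(\|E\|_\tau+\|E'\|_\tau).$$
Moreover $\langle S'\rangle$ is within $Cr$ of $\mathrm{diag}(4\omega_jc_j^2)$, so it has a bounded inverse. If $Y=M\xi$, then $\partial K^{\rm t}JY=S\xi^\parallel+S'\xi^\perp$. Taking averages, we get
$$|\langle\xi^\perp\rangle|\le C|\langle\partial K^{\rm t}JY\rangle|+C(\|E\|_\tau+\|E'\|_\tau)\|Y\|_\tau. \tag{A.2}$$

First take $Y=E+(0,hu)=DK-J\nabla H_{\eta+h}(K)$. Then
$$\langle\partial K^{\rm t}JY\rangle=\langle S\rangle\omega+\langle\partial(H_{\eta+h}\circ K)\rangle=0,$$
and $\|Y\|_k\le C\|E\|_k$. So (A.2) gives the first bound in (4.6).

Next consider the intermediate state, and let $Y$ be a column of $\tilde E'$. Averaging the second equation in (A.1) gives
$$|\langle\partial K_+^{\rm t}J\tilde E'\rangle|\le C\|E_+\|_{k+1/2}.$$
So (A.2) gives the second bound in (4.6). ∎
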